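\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand\bc{\mathbb C}
\newcommand\bq{\mathbb Q}
\newcommand\bz{\mathbb Z}
\newcommand\bp{\mathbb P}
\newcommand\bl{\mathbb L}
\newcommand\bv{\mathbb V}
\newcommand\bw{\mathbb W}
\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}
\newcommand\fa{\mathfrak a}
\newcommand\ft{\mathfrak t}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fso{\mathfrak{so}}
\newcommand\fsp{\mathfrak{sp}}
\newcommand\Hpar{H^1_{\mathrm{par}}}
\newcommand\Gder{G^{\mathrm{der}}}
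\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}

\title{Privileged local systems with an interior Hodge number one are motivic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a privileged local system of any rank $r$ on a smooth quasi-projective variety is of geometric origin if one of its Hodge numbers, other than the first and the last, equals one. This happens, for example, when a local monodromy has a Jordan block of size greater than $r/2+1$. It is enough that the local system be isolated among those with the same tangent space dimension, so all rigid local systems with such a Hodge number are covered. The rank $3$ theorem of Meng and Wu follows. In rank $4$ a single Hodge type is left open, and on projective varieties all privileged $\SL_4$- and $\SL_5$-local systems are of geometric origin.
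\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Meng and Wu \cite[Theorem 1.4]{MW} proved that quasi-privileged $\SL_3$-local systems on smooth projective varieties are of geometric origin. The purpose of this paper is to prove a theorem of this kind in every rank, on quasi-projective varieties, and under a local form of their hypothesis.

\begin{definition}
A complex local system on a smooth variety is \emph{of geometric origin} if, over some dense Zariski open subset $U$, it occurs as a subquotient of $R^if_*\bc$ for a smooth proper morphism $f:Y\to U$.
\end{definition}

Throughout, $X$ is a connected smooth quasi-projective complex variety. We fix a smooth projective compactification $j:X\to\overline X$ with simple normal crossings boundary, and loops $\gamma_i$ around the boundary components. Let $\bv$ be an irreducible local system of rank $r$ on $X$. We always assume that $\det\bv$ has finite order and that the local monodromies are quasi-unipotent. Let $M_{\mathrm{Betti}}(\bv)$ be the moduli space of irreducible local systems having the same rank, determinant and conjugacy classes of local monodromies as $\bv$. By \cite[Section 2]{EG18}, its tangent space at $\bw$ has dimension
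\[
\tau(\bw)=\dim H^1(\overline X,j_{!*}\End^0(\bw)).
\]

\begin{definition}\label{def:privileged}
Put $\Sigma(\bv)=\{\bw\in M_{\mathrm{Betti}}(\bv):\tau(\bw)=\tau(\bv)\}$. The local system $\bv$ is \emph{privileged} if $\Sigma(\bv)=\{\bv\}$, \emph{quasi-privileged} if $\Sigma(\bv)$ is finite, and \emph{locally privileged} if $\bv$ is an isolated point of $\Sigma(\bv)$.
\end{definition}

\begin{remark}
The first notion is due to Esnault and Groechenig \cite[Definition 2.2]{EG26}, and the second, for projective $X$, to Meng and Wu. Each notion implies the next. Cohomologically rigid local systems are quasi-privileged, and all rigid local systems are locally privileged. The theorems below therefore contain cases of Simpson's conjecture \cite{Si92} that rigid local systems are of geometric origin.
\end{remark}

We will see that a locally privileged local system and its Galois conjugates underlie polarizable complex variations of Hodge structure, which are unique up to a shift. We list the nonzero Hodge numbers in order as $(h^1,\dots,h^n)$, and call $h^2,\dots,h^{n-1}$ the \emph{interior} Hodge numbers. Here is the main result.

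\begin{theorem}\label{thm:main}
Let $\bv$ be a locally privileged local system of any rank on $X$. If $\bv$ or one of its Galois conjugates has an interior Hodge number equal to $1$, then $\bv$ is of geometric origin.
\end{theorem}

No integrality is assumed. The hypothesis can often be read off from a single local monodromy. The theorem also has a version for other structure groups, for which the terminology is explained in \S\ref{subsec:setting}.

\begin{theorem}\label{thm:monodromy}
\begin{enumerate}
\item Let $\bv$ be a locally privileged local system of rank $r$ on $X$. If one of its local monodromies has a Jordan block of size greater than $r/2+1$, then $\bv$ is of geometric origin.
\item Let $G$ be a connected almost simple group, and let $\rho:\pi_1(X)\to G$ be Zariski-dense and quasi-unipotent at infinity. Suppose that $\rho$ is rigid, or more generally locally privileged, as a $G$-local system. If the unipotent part of some $\rho(\gamma_i)$ is regular, then $\rho$ is of geometric origin.
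\end{enumerate}
\end{theorem}

In small rank, we obtain the following.

\begin{theorem}\label{thm:small}
Let $\bv$ be a local system of rank $r$ on $X$ which is quasi-privileged, or more generally locally privileged and integral. Then $\bv$ is of geometric origin in each of these cases:
\begin{enumerate}
\item $r\le 3$;
\item $r=4$, except possibly when the monodromy Lie algebra is $\fsl_4$ and some Galois conjugate of $\bv$ has Hodge numbers $(1,2,1)$ and a period map of rank two;
\item $r\le 5$ and $\bv$ is self-dual.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:five}
On a smooth projective variety, every privileged $\SL_r$-local system with $r\le5$ is of geometric origin.
\end{corollary}

One would like to remove the exception in Theorem \ref{thm:small}(2), which would prove Simpson's conjecture for all cohomologically rigid local systems of rank $4$. We have not been able to do this.

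\subsection{Methods}
For rigid local systems, geometric origin is due to Katz on curves \cite{Ka}, and to Corlette and Simpson in rank $2$ \cite{CS}. F\ae rgeman extended Katz's theorem to reductive groups \cite{Fa}. Langer and Simpson treated rigid integral $\SL_3$-local systems on projective varieties \cite[Theorem 1.3]{LS}. Their key step, on which \cite{MW} also relies, uses birational geometry to show that a Zariski-dense variation of type $(1,1,1)$ factors projectively through an orbicurve. Theorem \ref{thm:small}(1) contains the main theorems of \cite{LS} and \cite{MW}, and our proof uses neither.

An interior Hodge number equal to $1$ forces part of the Hodge filtration to move along a curve in a flag variety. The differential invariants of this curve are rational functions on $X$. There are two cases.
\begin{enumerate}
\item[Case 1:] All of these functions are constant. Then the curve is homogeneous, the monodromy Lie algebra is $\fsl_2$, and \cite{CS} applies.
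\item[Case 2:] One of them is nonconstant. Then $\bv$ factors projectively through a curve. We show that it is cohomologically rigid there, and apply Katz's theorem.
\end{enumerate}
The use of differential invariants goes back to \'E.~Cartan, and the dichotomy is a simple instance of the Ax--Schanuel phenomenon \cite{BT,BCFN}. In Case 2 we extend to all ranks the idea of \cite[Proposition 4.6]{MW}: the adjoint local system has too many Hodge numbers to occur in the first cohomology of a fiber.

\subsection{Structure of the paper}
Section \ref{sec:background} fixes the setting and recalls the Hodge theory that we need. Section \ref{sec:reduction} establishes the basic properties of locally privileged local systems and proves the factorization theorem. Section \ref{sec:rigidity} treats local systems that come from a curve and proves Theorem \ref{thm:main}. Section \ref{sec:applications} contains the proofs of the other results, and an example.

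\section{Background on local systems and harmonic bundles}\label{sec:background}

\subsection{Covers}\label{subsec:covers}
Local systems with finite monodromy are of geometric origin. Geometric origin is preserved by tensor products, subquotients, dominant pullbacks and the action of $\Aut(\bc)$ on coefficients. By a \emph{cover} of $X$ we mean a connected finite \'etale cover $g$ of a dense open subset. Since $\bv$ is a summand of $g_*g^*\bv$ on that subset, geometric origin can be tested on a cover.

Suppose that the identity component $M^0$ of the algebraic monodromy group of a local system is semisimple. Then on a suitable cover the monodromy lifts to the simply connected cover of $M^0$. Indeed, once the monodromy lies in $M^0$, the obstruction is a class in $H^2$ with finite coefficients, and it dies over a finite extension of the function field. Such lifts inherit quasi-unipotence at infinity.

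\subsection{The setting}\label{subsec:setting}
Fix a connected reductive group $G$ and an irreducible representation $G\to\GL(V_0)$ with finite kernel. Except in Theorem \ref{thm:monodromy}(2), we only need $G=\GL_r$ and $V_0=\bc^r$. Let $\fg$ be the Lie algebra of the derived group $\Gder$.

Let $\rho:\pi_1(X)\to G$ be quasi-unipotent at infinity, with finite image in $G/\Gder$. Assume that the associated local system $\bv$ with fiber $V_0$ is irreducible. Let $M$ be the Zariski closure of the image of $\rho$. It is reductive, and its Lie algebra satisfies $\fm\subseteq\fg\subseteq\End^0(V_0)$. We use the letters $\fm$ and $\fg$ for the corresponding local systems and bundles as well. We say that $\rho$ is of geometric origin if the local system attached to each representation of $G$ is.

For a local system $A$ on $X$, put
\[
\Hpar(X,A)=\ker\Big(H^1(\pi_1(X),A)\to\bigoplus_iH^1(\bz\gamma_i,A)\Big).
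\]
This space equals $H^1(\overline X,j_{!*}A)$ by \cite[Proposition 2.3 and Remark 2.4]{EG18}.

Let $R$ be the variety of homomorphisms $\rho':\pi_1(X)\to G$ which are irreducible on $V_0$, agree with $\rho$ in $G/\Gder$, and have $\rho'(\gamma_i)$ conjugate to $\rho(\gamma_i)$ for all $i$. Put $\tau(\rho')=\dim\Hpar(X,\fg_{\rho'})$. The rank of $\Ad\rho'(\gamma_i)-1$ is constant on $R$, so the cocycles representing classes in $\Hpar$ form the kernel of a map of vector bundles on $R$. The coboundaries have constant dimension $\dim\fg$. Hence $\tau$ is upper semicontinuous for the Zariski topology.

We call $\rho$ \emph{locally privileged} if its conjugacy class is open in $\{\rho'\in R:\tau(\rho')=\tau(\rho)\}$. The Zariski and the classical topology give the same condition, and it does not depend on $V_0$. For $G=\GL_r$ it agrees with Definition \ref{def:privileged}.

\subsection{Harmonic bundles}
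We use the following results. All local systems in this list are semisimple and quasi-unipotent at infinity.

\begin{enumerate}
\item[(H1)] Such a local system has a tame pure imaginary pluriharmonic metric, unique up to flat automorphisms \cite{JZ}, \cite[Part 5]{Mo07}. The flat connection then decomposes as $\nabla=\nabla^u+\theta+\theta^*$, where $\nabla^u$ is unitary and $\theta$ is the Higgs field. The decomposition is compatible with tensor operations and pullbacks, and each of its three terms kills the global flat sections.
\item[(H2)] The residues of $\theta$ are nilpotent. The conjugacy class of a local monodromy is determined by the parabolic weights and the Jordan types of the graded residues \cite[table on p.~720]{Si90}.
\item[(H3)] The cohomology of the intermediate extension is isomorphic to the space of $L^2$ harmonic forms, for a Poincar\'e-like K\"ahler metric on $X$ \cite[\S1.2, in particular Theorem 1.3 and Remark 1.5]{Mo22}.
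\item[(H4)] For a polarizable complex variation of Hodge structure, the Hodge metric is a metric as in (H1). The Hodge filtration is algebraic for the regular singular algebraic structure. If the variation has $n$ consecutive Hodge degrees, then the Jordan blocks of the local monodromies have size at most $n$ \cite{Sch,Deng}.
\item[(H5)] An irreducible local system carries at most one polarizable complex variation of Hodge structure, up to a shift. Each irreducible summand of a polarizable variation carries one, with no more nonzero Hodge numbers than the whole \cite[Proposition 1.13]{De87}.
\end{enumerate}

A reductive group is the stabilizer of its invariant tensors. So by (H1) the forms $\theta$ and $\theta^*$ take values in $\fm$, and $\fm$ is stable under adjoints. A \emph{grading} of $\rho$ is a self-adjoint section $H$ of $\fm$ with $\nabla^uH=0$ and $[H,\theta]=-\theta$. The next lemma is standard; compare \cite[Section 4]{Si92}.

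\begin{lemma}\label{lem:grading}
The local system $\bv$ underlies a polarizable complex variation of Hodge structure if and only if $\rho$ has a grading $H$. In that case, let $\bw$ be an irreducible local system obtained from a representation of $M$, or from a lift as in \S\ref{subsec:covers}. Then the eigenspaces of $H$ define a polarizable variation on $\bw$, and successive eigenvalues differ by $1$.
\end{lemma}

\begin{proof}
Let $H$ be a grading. The metric determines a compact form of each fiber of $\fm$, hence a metric on $\bw$, and $\nabla^u$, $\theta$ and $H$ act on $\bw$. The eigenspaces of $H$ are orthogonal and $\nabla^u$-parallel. The operator $\theta$ lowers the eigenvalue by $1$, and $\theta^*$ raises it by $1$. So the sum of the eigenspaces over a maximal string $a,a+1,\dots$ of eigenvalues is flat. By irreducibility there is just one string, and we get a polarized variation.

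Conversely, let $H'$ act by $p$ on the $p$-th Hodge bundle of $\bv$. Let $H$ be its component in $\fm$ for the flat decomposition $\End(\bv)=\fm\oplus\fm^\perp$ given by the trace form. The decomposition is preserved by $\nabla^u$, by adjoints, and by the bracket with $\theta$. Since $[H',\theta]=-\theta$ lies in $\fm$, the section $H$ is a grading.
\end{proof}

We write $V^1,\dots,V^n$ for the eigenbundles of $H$ on $\bv$ in increasing order of eigenvalue, $h^p$ for the rank of $V^p$, and $F^p=\bigoplus_{q\ge p}V^q$ for the Hodge filtration.

\section{Reduction to factoring through a curve}\label{sec:reduction}

The first two propositions extend \cite[Proposition 3.1]{MW} and \cite[Theorems 2.7 and 2.8]{EG26}, and follow the same lines.

\begin{proposition}\label{prop:vhs}
If $\rho$ is locally privileged, then $\bv$ underlies a polarizable complex variation of Hodge structure. When $G=\GL_r$, the Galois conjugates of $\bv$ are locally privileged too.
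\end{proposition}

\begin{proof}
The second assertion holds because the condition can be stated in the Zariski topology and $\Aut(\bc)$ preserves $\tau$.

For $|t|=1$, the connection $\nabla_t=\nabla^u+t\theta+\bar t\theta^*$ on the principal $G$-bundle of $\rho$ is flat and has the same harmonic metric. Its monodromy $\rho_t$ depends continuously on $t$. It agrees with $\rho$ in $G/\Gder$, because $\theta$ takes values in $\fg$.

Choose an embedding $G\subseteq\GL_N$. By (H2), $\rho_t(\gamma_i)$ stays in one conjugacy class of $\GL_N$. This class meets $G$ in finitely many $G$-classes, each open and closed in the intersection \cite{Ri}. Hence $\rho_t\in R$ for $t$ near $1$.

Let $\bar\partial$ be the $(0,1)$-part of $\nabla^u$. By the K\"ahler identities, the Laplacian of $\nabla_t$ on $\fg$-valued forms is twice that of $\bar\partial+t\theta$. Multiplication by $t^p$ on forms of type $(p,q)$ is unitary and conjugates $\bar\partial+\theta$ to $\bar\partial+t\theta$. So (H3) gives $\tau(\rho_t)=\tau(\rho)$.

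Thus $\rho_t$ is conjugate to $\rho$ for $t$ near $1$. Take such a $t$ of infinite order, and a flat isomorphism $g:(\bv,\nabla_t)\to(\bv,\nabla)$. By uniqueness in (H1), we may scale $g$ to be unitary. Then $g$ is $\nabla^u$-parallel and $g\theta g^{-1}=t^{-1}\theta$. The eigenspaces of $g$ form a Hodge decomposition, as in \cite[Lemma 4.1]{Si92}.
\end{proof}

\begin{proposition}\label{prop:integral}
A quasi-privileged local system $\bv$ is integral.
\end{proposition}

\begin{proof}
We apply the counting argument of \cite[Section 3]{EG18} to the set $S=\bigcup_{\sigma\in\Aut(\bc)}\Sigma(\sigma\cdot\bv)$. The determinant and the local monodromy classes have finitely many Galois conjugates, so $S$ is finite. It is stable under $\Aut(\bc)$. Its members are therefore defined over a number field, and they are all $\ell$-adically bounded for some prime $\ell$. By \cite[Corollaries 2.3 and 2.5]{Ba}, it suffices to show that they become bounded under any given isomorphism $\bc\cong\overline\bq_{\ell'}$. Fix also an isomorphism $\bc\cong\overline\bq_\ell$.

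Spread out $X\subseteq\overline X$ and choose a closed point $s$ of the base of large characteristic, as in \cite[Section 3]{EG18}. Through the specialization map, irreducible tame lisse sheaves on $X_{\bar s}$ give bounded irreducible local systems on $X$. This assignment is injective on isomorphism classes, and it preserves the determinant, the local monodromies and, by local acyclicity, $\tau$. By the choice of $s$, all members of $S$ arise from $\overline\bq_\ell$-sheaves in this way.

An open subgroup of the Galois group of $k(s)$ preserves these three invariants, so it permutes these finitely many sheaves. After enlarging $k(s)$, each of them thus descends to a sheaf $\mathcal W$ on $X_s$ with determinant of finite order \cite[Proposition 3.1]{EG18}. Let $\mathcal W'$ be its $\ell'$-adic companion for the chosen isomorphisms \cite[Theorem 1.1]{Dr}. As in \cite[Section 3]{EG18}, $\mathcal W'$ is tame and geometrically irreducible, and geometrically distinct sheaves have geometrically distinct companions.

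We check that $\mathcal W'$ has the same three invariants as $\mathcal W$. This is clear for the determinant. For the local monodromies, restrict to a curve transverse to the boundary. The semisimplified representations of the local Weil groups correspond by \cite[Th\'eor\`eme 9.8]{De73}, and they determine the Jordan types by purity \cite[Th\'eor\`eme 1.8.4]{De80}. Finally, by \cite[Lemma 3.4]{EG18}, $\tau(\mathcal W)$ is the dimension of the weight one part of $H^*(X_{\bar s},\End^0\mathcal W)$, and this part lies in degree $1$. So $\tau$ is determined by the $L$-function of $\End^0\mathcal W$, which is shared by its companion.

We obtain an injection $S\to S$ whose image consists of $\ell'$-adically bounded local systems. Since $S$ is finite, all its members are bounded.
\end{proof}

The following is well known; see \cite[Theorem 5]{Si92}, \cite[Section 8]{CS} and \cite[Section 7]{LS}.

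\begin{proposition}\label{prop:weightone}
Let $\bw$ be an irreducible integral local system. Suppose that each Galois conjugate of $\bw$ underlies a polarizable complex variation with at most two nonzero Hodge numbers. Then $\bw$ is a summand of the first cohomology of an abelian scheme.
\end{proposition}

\begin{proof}
Restriction of scalars gives a $\bz$-local system $\bl$ such that $\bl\otimes\bc$ is a sum of conjugates of $\bw$. Give $\bl\otimes\bc$ a variation with types $(1,0)$ and $(0,1)$, polarized by a flat Hermitian form $\psi$. Choose a nearby flat Hermitian form $\psi'$ defined over $\bq(i)$. Then $\psi'(u,v)=\psi(Bu,v)$ for a flat self-adjoint $B$ near $1$. After transporting the variation by $B^{-1/2}$, we may assume $\psi=\psi'$.

Now $\bl\otimes\bz[i]$ is a lattice in the real local system underlying $\bl\otimes\bc$. It carries an integral variation of weight one, polarized by a multiple of $\operatorname{Im}\psi$. It comes from an abelian scheme by \cite[Rappel 4.4.3]{De71}.
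\end{proof}

\subsection{A Hodge number equal to one}
For the rest of this section, $\rho$ is not assumed to be locally privileged. We assume that it has a grading $H$ and that $h^p=1$ for some $p$. Let $Y$ be the variety of flags $F'\subset F\subseteq V_0$ with $\dim F=\operatorname{rank}F^p$ and $\dim F/F'=1$. On the universal cover we have an equivariant holomorphic map
\[
\phi=(F^{p+1},F^p):\widetilde X\to Y.
\]
Its differential consists of the components $V^{p+1}\to V^p$ and $V^p\to V^{p-1}$ of $\theta$. By its \emph{rank} we mean the generic rank of $d\phi$.

\begin{lemma}\label{lem:irreducible}
The group $M^0$ is semisimple and acts irreducibly on $V_0$. A nonzero ideal of $\fm$ has no one-dimensional subquotient in $V_0$. In particular it fixes no point of $Y$.
\end{lemma}

\begin{proof}
View $H$ as an equivariant map $z\mapsto H_z$ from $\widetilde X$ to $\fm$. Let $V_1\subseteq V_0$ be an irreducible $M^0$-submodule. It is stable under every $H_z$, and the multiplicities of the eigenvalues of $H_z$ on $V_1$ do not depend on $z$. By equivariance, the translates $\rho(\gamma)V_1$ have the same multiplicities. Since $V_0$ is a direct sum of such translates, the number of summands divides $h^p=1$.

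The center of $M^0$ therefore acts by scalars. As $\fm\subseteq\End^0(V_0)$, this center is finite. An ideal of $\fm$ is semisimple and acts isotypically on $V_0$. If it has a one-dimensional subquotient, then it acts trivially, so it is zero.
\end{proof}

\begin{lemma}\label{lem:rankone}
If $1<p<n$, then $\phi$ has rank one.
\end{lemma}

\begin{proof}
In local frames, $\theta:V^{p+1}\to V^p$ is a row of $1$-forms $a_i$, and $\theta:V^p\to V^{p-1}$ is a column of $1$-forms $b_k$. Neither vanishes identically, for otherwise $F^{p+1}$ or $F^p$ would be flat. The equation $\theta\wedge\theta=0$ says that $b_k\wedge a_i=0$ for all $i$ and $k$. So at a general point all these forms are multiples of one form.
\end{proof}

When $\phi$ has rank one, a \emph{first integral} is a nonconstant rational function $u$ on $X$ with $\ker du=\ker d\phi$ at a general point.

\begin{proposition}\label{prop:firstintegral}
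If $\phi$ has rank one, then either there is a first integral or $\fm\cong\fsl_2$.
\end{proposition}

\begin{proof}
Let $P\to X$ be the algebraic principal $M$-bundle with regular singular flat connection attached to $\rho$ \cite{De70}. It is connected. By (H4), $\phi$ is induced by an $M$-equivariant morphism $\Phi:P\to Y$. Choose a dense open subset $X^\circ$ on which $d\phi$ has rank exactly one, and on which there is an algebraic vector field $\xi$ with $d\phi(\xi)$ nowhere zero. The preimage $\widetilde X^\circ$ of $X^\circ$ in $\widetilde X$ is connected. Near each of its points, the image of $\phi$ is a germ of smooth curve.

Let $J^k$ be the variety of $k$-jets of smooth unparametrized curves in $Y$. Taking the jet of the image germ defines a map $\widetilde X^\circ\to J^k$, which is locally constant on the fibers of $\phi$. It is induced by an $M$-equivariant morphism $\Phi_k:P|_{X^\circ}\to J^k$, because the jet is a rational expression in the derivatives of $\Phi$ along the horizontal lift of $\xi$.

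Let $Z_k$ be the closure of the image of $\Phi_k$. By Rosenlicht's theorem \cite{Ro}, finitely many $M$-invariant rational functions on $Z_k$ separate the orbits in a dense invariant open subset. Their pullbacks to $P$ descend to rational functions on $X$, each of which is constant or a first integral.

Suppose there is no first integral. Then for each $k$ there is a dense open $X_k\subseteq X^\circ$ over which $\Phi_k$ takes values in a single orbit. The intersection of the $X_k$ is nonempty. Choose a point of $\widetilde X$ above it, and let $c$ be the image germ there. Take local coordinates $(t,y)$ on $Y$, with $y$ a vector, such that $c(t)=(t,0)$. Then $J^k$ has local coordinates $(t,y,y',\dots,y^{(k)})$, and the jets of $c$ form the curve $(t,0,\dots,0)$.

For small $t$ this curve lies in one orbit. So the set $\fa_k$ of elements of $\fm$ which induce the tangent vector $(1,0,\dots,0)$ at the origin of $J^k$ is a nonempty affine subspace. The $\fa_k$ decrease, so some $A$ belongs to all of them. Write the vector field of $A$ on $Y$ as $a\,\partial_t+b\,\partial_y$. To first order its flow moves $c$ to the graph of $\varepsilon\, b(t,0)$. The vector that it induces at the origin of $J^k$ is therefore
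\[
\big(a,\ b,\ \partial_tb,\ \dots,\ \partial_t^kb\big)(0,0).
\]
Hence $a(0,0)=1$ and $b(t,0)\equiv0$. In other words, $c$ is an integral curve of $A$.

Let $\fa\subseteq\fm$ be the space of elements whose vector field at $\phi(z)$ lies in the image of $d\phi_z$ for every $z\in\widetilde X^\circ$. By analytic continuation $A\in\fa$. The space $\fa$ is stable under monodromy, so it is an ideal. Let $O$ be the orbit of $c(0)$ under the corresponding connected normal subgroup of $M^0$. Its tangent space at $c(0)$ is a line, so $O$ is an algebraic curve, and it contains $c$. By analytic continuation, $\overline O$ is the Zariski closure of $\phi(\widetilde X)$. Thus $\overline O$ is stable under $M$. By Lemma \ref{lem:irreducible}, the semisimple group $M^0$ acts on this curve with finite kernel. It follows that $\fm\cong\fsl_2$.
\end{proof}

The next theorem extends \cite[Theorem 5.1]{LS} to all ranks and to open varieties.

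\begin{theorem}\label{thm:factor}
Suppose that $h^p=1$ and that $\phi$ has rank one. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] $\fm\cong\fsl_2$. On a cover of $X$, the representation $\rho$ is the composite of a homomorphism $\SL_2\to G$ with the monodromy of a rank $2$ summand of the first cohomology of an abelian scheme.
\item[(b)] There are a dense open $U\subseteq X$, a smooth affine curve $C$, and a morphism $f:U\to C$ with connected fibers, such that $\rho$ maps the fundamental group of a fiber into the center of $G$. Moreover, $U$ is the complement of a relative simple normal crossings divisor in a smooth projective family $\bar f$ over $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\fm\cong\fsl_2$. On a Galois cover $X'$, lift $\rho$ to a Zariski-dense $\SL_2$-local system. By \cite[Corollary 8.4]{CS}, this local system is a summand of the first cohomology of an abelian scheme, or else it factors projectively through an orbicurve. The first possibility is (a). In the second, $\fm$ is a trivial local system on the components of a general fiber. By (H1), $\theta$ vanishes along these fibers, so there is a first integral on $X'$. Its Galois conjugates over $X$ are first integrals, and one of their elementary symmetric functions is nonconstant. So there is a first integral on $X$.

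By Proposition \ref{prop:firstintegral}, it remains to deduce (b) from the existence of a first integral $u$. Let $\bc(C)$ be the algebraic closure of $\bc(u)$ in $\bc(X)$. After resolving singularities and removing finitely many fibers, we get $f:U\to C$ of the required shape. The map $\phi$ is locally constant above a fiber $F$, so $\rho(\pi_1(F))$ fixes a point of $Y$. The Zariski closure of this group is normal in $M$, hence finite by Lemma \ref{lem:irreducible}. It therefore commutes with $M^0$ and acts on $V_0$ by scalars. As $G$ is connected and acts with finite kernel, it is central in $G$.
\end{proof}

\section{Cohomological rigidity when factoring through a curve}\label{sec:rigidity}

The following generalizes \cite[Theorem 4.1]{MW}.

\begin{theorem}\label{thm:rigid}
Suppose that $\rho$ is locally privileged, that $h^p=1$ for some $p$, and that $\phi$ has rank one. Then $\rho$ is of geometric origin.

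More precisely, in case \textup{(b)} of Theorem \ref{thm:factor}, we have $\tau(\rho)=0$ and $C\subset\bp^1$. On $U$ we then have $\rho=\chi\cdot f^*\rho_C$, where $\chi$ is central of finite order, and $\rho_C$ is a cohomologically rigid $\Gder$-local system with quasi-unipotent local monodromies.
\end{theorem}

In case (a) the conclusion follows from \S\ref{subsec:covers}. So assume that (b) holds. Since $\pi_1(C)$ is free, the induced homomorphism from $\pi_1(C)$ to the adjoint group lifts to $\rho_C:\pi_1(C)\to\Gder$. Then $\rho=\chi\cdot f^*\rho_C$ for a homomorphism $\chi$ from $\pi_1(U)$ to the center of $G$. It has finite order, since $\rho$ has finite image in $G/\Gder$. In particular, $\fg$ descends to $C$.

\begin{proposition}\label{prop:hom}
In this situation, $\Hom_{\pi_1(C)}(\fg,R^1f_*\bc)=0$.
\end{proposition}

\begin{proof}
The local system $R^1f_*\bc$ contains $R^1\bar f_*\bc$, and the quotient has finite monodromy. So each of its irreducible constituents carries a polarizable variation with at most two nonzero Hodge numbers, and so does the pullback to $U$. By (H5), it suffices to show that $H$ has at least three eigenvalues on each irreducible summand $\ft$ of $\fg$.

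By Lemma \ref{lem:irreducible}, the center of $M^0$ acts trivially on $\ft\subseteq\End^0(V_0)$. Hence the weights of $\ft$ lie in the root lattice of $\fm$, and $0$ is a weight. So $0$ is an eigenvalue of $H$.

By Schur's lemma, $\fm$ acts nontrivially on $\ft$, so the kernel of this action is a proper ideal. If the kernel contained $H$, the complementary ideal would commute with $H$ and preserve the line $V^p$. This contradicts Lemma \ref{lem:irreducible}. Thus $H$ is nonzero on $\ft$. It is diagonalizable with real eigenvalues, and its trace is zero because $\fm$ is semisimple. So it has a positive and a negative eigenvalue as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\overline C$ be the smooth completion of $C$, and let $g$ be its genus. For $c\in\overline C\setminus C$, let $\delta_c$ be a loop around $c$.

For a prime divisor $E$ of $\overline X$ contained in $\overline X\setminus U$, let $\gamma_E\in\pi_1(U)$ be a loop around $E$. The rational map $\overline X\dashrightarrow\overline C$ is defined at the generic point of $E$. So $f_*\gamma_E$ is conjugate to $\delta_c^e$ with $e\ge1$ if $E$ maps to a puncture $c$, and is trivial otherwise. Every puncture lies under some $E$: a nonconstant function on $\overline C$ whose only pole is $c$ has a polar divisor on $\overline X$. In particular, each $\rho_C(\delta_c)$ is quasi-unipotent. Recall also that the kernel of $\pi_1(U)\to\pi_1(X)$ is normally generated by the $\gamma_E$ for which $E$ meets $X$.

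\emph{Step 1: deformations.} Consider the homomorphisms $\rho_C':\pi_1(C)\to\Gder$ such that each $\rho'_C(\delta_c)$ lies in the conjugacy class $\mathcal K_c$ of $\rho_C(\delta_c)$. We have $H^0(C,\fg)=0$. So near $\rho_C$ these homomorphisms form a smooth variety of dimension $\dim\fg+d$, where
\[
d=(2g-2)\dim\fg+\sum_c\dim\mathcal K_c=\dim\Hpar(C,\fg_{\rho_C'})
\]
is independent of $\rho'_C$ \cite{We}. Put $\rho'=\chi\cdot f^*\rho_C'$. Then $\rho'(\gamma_E)$ is conjugate to $\rho(\gamma_E)$ for every $E$. Hence $\rho'$ descends to $\pi_1(X)$, and lies in $R$ when $\rho'_C$ is near $\rho_C$. As $f_*$ is surjective, $\rho'$ is conjugate to $\rho$ only if $\rho_C'$ is conjugate to $\rho_C$.

\emph{Step 2: $\tau(\rho')\ge d$.} Pullback embeds $\Hpar(C,\fg_{\rho_C'})$ into $H^1(U,\fg_{\rho'})$. The classes in the image vanish on every $\bz\gamma_E$. If $E$ meets $X$, then $\gamma_E$ acts trivially, so the representing cocycles vanish at $\gamma_E$. The classes therefore descend to $X$, and they lie in $\Hpar(X,\fg_{\rho'})$.

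\emph{Step 3: $\tau(\rho)=d$.} Since $\fg$ is self-dual, the Leray spectral sequence gives an exact sequence
\[
0\to H^1(C,\fg)\to H^1(U,\fg)\to\Hom_{\pi_1(C)}(\fg,R^1f_*\bc).
\]
By Proposition \ref{prop:hom}, any $\eta\in\Hpar(X,\fg)$ restricts on $U$ to $f^*\eta_C$ for some $\eta_C\in H^1(C,\fg)$. Given a puncture $c$, choose $E$ above it. As $\eta$ vanishes on $\bz\gamma_E$, the class $\eta_C$ vanishes on $\bz\delta_c^e$. Restriction to a subgroup of finite index is injective in characteristic zero, so $\eta_C$ vanishes on $\bz\delta_c$. Thus $\eta_C\in\Hpar(C,\fg)$. Restriction from $X$ to $U$ is injective on $H^1$, so $\tau(\rho)\le d$. Step 2 gives equality.

\emph{Step 4: conclusion.} By semicontinuity, $d\le\tau(\rho')\le\tau(\rho)=d$ for all $\rho_C'$ near $\rho_C$. Since $\rho$ is locally privileged, all these $\rho'_C$ are conjugate to $\rho_C$. Hence $d=0$. If $g\ge1$, this forces $g=1$ and every $\mathcal K_c$ to be central. The adjoint monodromy would then be abelian, whereas $\fm$ is semisimple and nonzero. So $g=0$.

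For $G=\GL_r$, the local system $\rho_C$ is of geometric origin by Katz's theorem \cite[Theorem 8.4.1]{Ka}. For general $G$ we use the main theorem of \cite{Fa}: on a smooth curve, an irreducible cohomologically rigid local system for a connected reductive group, with quasi-unipotent local monodromies and abelianization of finite order, is of geometric origin. In both cases $\rho=\chi\cdot f^*\rho_C$ is of geometric origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:vhs} and \S\ref{subsec:covers}, we may replace $\bv$ by the conjugate that has an interior Hodge number $h^p=1$. The map $\phi$ has rank one by Lemma \ref{lem:rankone}, and Theorem \ref{thm:rigid} applies.
\end{proof}

\section{Applications and an example}\label{sec:applications}

If none of the interior Hodge numbers in $(h^1,\dots,h^n)$ equals $1$, then
\begin{equation}\label{eq:count}
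r\ge 2n-2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
(1) By (H4) we have $n>r/2+1$. So \eqref{eq:count} fails, and Theorem \ref{thm:main} applies.

(2) Every nontrivial irreducible representation of $G$ can serve as $V_0$. By Proposition \ref{prop:vhs} and Lemma \ref{lem:grading}, $\rho$ has a grading $H$. Take its value at one point. Choose a Cartan subalgebra containing $H$, and simple roots $\alpha_i$ with $n_i=\alpha_i(H)\ge0$. Let $\omega_i$ be the fundamental weights. Choose $k\ge2$ such that all $k\omega_i$ are characters of the maximal torus of $G$.

In the representation with highest weight $k\omega_i$, the weight $k\omega_i-\alpha_i$ has multiplicity one. Every weight other than the highest is obtained from this one by subtracting simple roots. If $n_i>0$, the two largest eigenvalues of $H$ thus differ by $n_i$. By Lemma \ref{lem:grading}, we get $n_i\in\{0,1\}$.

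Let $\sum m_i\alpha_i$ be the highest root. The variation on $\fg$ has $1+2\sum m_in_i$ Hodge degrees. A regular unipotent element has a Jordan block of size $1+2\sum m_i$ on $\fg$. By (H4), all $n_i$ equal $1$.

Now let $V_0$ have highest weight $k\omega_1$. The weights $k\omega_1$, $k\omega_1-\alpha_1$ and $k\omega_1-2\alpha_1$ give the three largest eigenvalues of $H$, and the second eigenvalue has multiplicity one. This is an interior Hodge number equal to $1$. We conclude by Lemma \ref{lem:rankone} and Theorem \ref{thm:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
By Propositions \ref{prop:vhs} and \ref{prop:integral}, all conjugates of $\bv$ are integral and locally privileged, and they underlie polarizable variations. By Theorem \ref{thm:main}, we may assume that none of them has an interior Hodge number equal to $1$. By Proposition \ref{prop:weightone}, after replacing $\bv$ by a conjugate, we may assume that $n\ge3$. Then $r\ge4$ by \eqref{eq:count}, which proves (1).

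If $r=4$, the Hodge numbers must be $(1,2,1)$. If $r=5$ and $\bv$ is self-dual, then $\bv$ is orthogonal. The grading of any conjugate then has eigenvalues $\pm a,\pm b,0$ with $a\ge b\ge0$. We have $b=0$, since otherwise $0$ gives an interior Hodge number equal to $1$. Hence $a\in\{0,1\}$, and $\bv$ itself has Hodge numbers $(1,3,1)$.

In both ranks, Lemma \ref{lem:irreducible} shows that $\fm$ is semisimple and irreducible. It is not $\fsl_2$, because $H$ is nonzero and has a repeated eigenvalue. So $\fm$ is $\fso_4$, $\fsp_4$ or $\fsl_4$ in rank $4$, and $\fso_5$ in rank $5$.

\emph{The orthogonal cases.} We use the Kuga--Satake construction. On a cover, lift the monodromy to the spin group. Then $\bv$ is a summand of a tensor product of two spin or half-spin local systems. Let $\bw$ be one of these. The squares of its monodromy eigenvalues are products of monodromy eigenvalues of $\bv$. So its traces are algebraic integers, and $\bw$ is integral by \cite{Ba}. By Lemma \ref{lem:grading}, each conjugate of $\bw$ underlies a polarizable variation. This variation has at most two nonzero Hodge numbers: for $\fso_4$ the rank of $\bw$ is $2$, and for $\fso_5$ the eigenvalues of the grading are $\pm a/2$. Proposition \ref{prop:weightone} shows that $\bw$, and hence $\bv$, is of geometric origin.

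\emph{The case $\fsp_4$.} Let $v$ span $V^3$ at a point, and let $\langle\ ,\ \rangle$ be a symplectic form preserved by $\fm$. For holomorphic tangent vectors $\xi$ and $\xi'$, the expression
\[
\langle\theta(\xi)v,\theta(\xi')v\rangle=-\langle v,\theta(\xi)\theta(\xi')v\rangle
\]
is both skew and symmetric in $(\xi,\xi')$, so it vanishes. The vectors $\theta(\xi)v$ thus span an isotropic subspace of the symplectic plane $V^2$. So for $p=3$ the map $\phi$ has rank at most one. It is nonconstant by irreducibility, and Theorem \ref{thm:rigid} applies.

\emph{The case $\fsl_4$.} Here $\bv$ is not self-dual, so (3) is proved. Take $p=3$ again. If $\phi$ has rank one, Theorem \ref{thm:rigid} applies. Otherwise the components $a_1,a_2$ of $\theta:V^3\to V^2$ are generically independent. The components $b_1,b_2$ of $\theta:V^2\to V^1$ satisfy $b_1\wedge a_1+b_2\wedge a_2=0$, so they lie in the span of $a_1$ and $a_2$. The period map then has rank two, which is the exception in (2).
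\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:five}]
The dual $\bv^\vee$ has trivial determinant and $\tau(\bv^\vee)=\tau(\bv)$. So a privileged $\bv$ is self-dual, as observed in \cite[Remark 4.2]{MW}. Now apply Theorem \ref{thm:small}(3).
\end{proof}

\subsection{An example at the bound}
For $k\ge2$, let $\bw_k$ be the irreducible hypergeometric local system of rank $k$ on $\bp^1\setminus\{0,1,\infty\}$ whose eigenvalues are all $1$ at $0$ and all $-1$ at $\infty$. It is cohomologically rigid and has a single Jordan block at $0$. By (H4), its Hodge numbers are $(1,\dots,1)$.

Let $\bv=\bw_k\boxtimes\bw_2$, which has rank $r=2k$, and let $\overline X$ be the blow-up of $\bp^1\times\bp^1$ at $(0,0)$. The K\"unneth formula shows that $\Hpar(X,\End^0(\bv))$ vanishes for the compactification $\bp^1\times\bp^1$. The exceptional divisor only adds a condition in the definition of $\Hpar$, so $\tau(\bv)=0$. The local monodromy around the exceptional divisor has a Jordan block of size $k+1=r/2+1$, and the Hodge numbers are $(1,2,\dots,2,1)$.

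This $\bv$ is of geometric origin. But its period map has rank two and its monodromy Lie algebra is not $\fsl_2$, so neither alternative of Theorem \ref{thm:factor} holds. Thus the classification underlying Theorem \ref{thm:monodromy}(1) fails, in every even rank $r\ge4$, once blocks of size $r/2+1$ are allowed.

\end{document}
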